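# Free Burnside groups are Kunze–Stein, and their Fourier algebras are Arens regular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a free Burnside group $G$ of rank at least two and large odd exponent satisfies $\ell^q(G)*\ell^2(G)\subset\ell^2(G)$ for every $1\le q<2$, and has property RD. It follows that its Fourier algebra is Arens regular. This answers negatively the question whether Arens regularity of $A(G)$ forces $G$ to be finite.

## 1. Introduction

Let $\lambda$ be the left regular representation of $G$, let $A(G)$ be the Fourier algebra, and let $B_\lambda(G)=C^*_\lambda(G)^*$.

**Previous results.** Lau and Wong [LW] proved that, for amenable $G$, the algebra $A(G)$ is Arens regular only if $G$ is finite. Forrest [F] proved that Arens regularity forces $G$ to be discrete with all amenable subgroups finite. In June 2026, Lau and Ülger [LU, §5] recorded that it was still unknown whether an infinite example exists. They also asked whether $A(G)$ and $B_\lambda(G)$ can have the same spectrum for an infinite discrete group.

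A group is *Kunze–Stein* if $L^q*L^2\subset L^2$ for all $1\le q<2$. Examples include connected semisimple Lie groups with finite centre [KS, Cw] and certain automorphism groups of trees [N]. I know of no earlier infinite discrete example.

Property RD is known for hyperbolic groups and for infinitely presented classical small cancellation groups; see [S]. Free Burnside groups of large odd exponent are known to be nonamenable [A, CST] and $C^*$-simple [OO]. Coulon and Steenbock [CS] proved $|V^3|\ge c|V|^2$ for finite subsets $V$ not contained in a cyclic subgroup, with $c$ independent of the exponent. They asked whether any group that is not virtually nilpotent satisfies $|V^3|\ge c|V|^{2+\epsilon}$ for all finite $V$ not contained in a virtually nilpotent subgroup.

**New results.** Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group, let $n$ be odd and sufficiently large in terms of $\Gamma$, and put $G=\Gamma/\Gamma^n$. This group is infinite. For $\Gamma=F_m$ it is the free Burnside group $B(m,n)$.

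**Theorem A.**

1. $G$ is Kunze–Stein, and $B_\lambda(G)\subset\ell^p(G)$ for every $p>2$.
2. $G$ has property RD: there is $C$ such that $\|\lambda(f)\|\le C(1+L)^C\|f\|_2$ whenever $f$ is supported in the word ball of radius $L$.
3. For each $\epsilon>0$ there is $c=c(G,\epsilon)>0$ such that $|AB|\ge c|A|^{1-\epsilon}|B|$ for all nonempty finite $A,B\subset G$. In particular, $|V^3|\ge c^2|V|^{3-2\epsilon}$.

**Theorem B.** $A(G)$ is Arens regular. Moreover, $B_\lambda(G)B_\lambda(G)\subset A(G)$, and the spectrum of $B_\lambda(G)$ is $G$. Both algebras are isomorphic, as Banach algebras, to closed algebras of Hilbert space operators.

These theorems answer the three questions above. The range $p>2$ is optimal, since $A(G)=\ell^2(G)$ would make $VN(G)$ reflexive.

**Method.** There is a parallel with the work of Lee and Samei [LS, §§3.4, 4.5] on Beurling–Fourier algebras of compact groups. They obtain Arens regularity from decay of multiplication at infinity, which makes both Arens products vanish on the annihilator of the weighted reduced $C^*$-algebra. They also observe that noncommutativity can itself supply the weight, inside certain subalgebras of unweighted Fourier algebras. We show that in a Burnside group such decay holds on the whole unweighted algebra.

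The decay comes from a bound on the number of solutions of $abc=1$. Apart from standard facts, the only result we assume is the construction recalled in §2.

## 2. The approximating spaces

We write $(x,y)_z$ for the Gromov product and $[x,y]$ for a geodesic. Balls are closed. A constant is *universal* if it is independent of $\Gamma,n,j$ and the parameter $\rho$ below. The notation $O(\cdot)$ always refers to universal constants.

**Theorem 2.1** (Delzant–Gromov [DG], Coulon [C]). *There are universal constants $\delta,\kappa,\rho_0\ge2$ with the following property. Let $\rho\ge\rho_0$ and let $n\ge n_0(\Gamma,\rho)$ be odd. Then $G$ is infinite and is the direct limit of epimorphisms $\Gamma=G_0\to G_1\to\cdots$. Put $K_j=\ker(G_j\to G_{j+1})$. There are $\varepsilon\in(0,1/\rho]$ and proper cocompact isometric actions of $G_j$ on proper geodesic $\delta$-hyperbolic spaces $X_j$ such that:*

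**(a)** *$X_0$ is a rescaled Cayley graph of $\Gamma$.*

**(b)** *There is a function $\nu$, independent of $j$, such that if $d(x,y)\ge\kappa+4t$, then at most $\nu(t)$ elements of $G_j$ move both $x$ and $y$ by at most $t$.*

**(c)** *$X_j$ carries an invariant family of subsets $Y$, called cylinders, with cyclic stabilizers. Each $Y$ is at Hausdorff distance $O(1)$ from a bi-infinite geodesic $\ell_Y$. For $Y\ne Y'$, the $t$-neighbourhoods of $\ell_Y$ and $\ell_{Y'}$ meet in a set of diameter $O(1+t)$.*

**(d)** *$X_{j+1}=\dot X_j/K_j$, where $\dot X_j$ is obtained from the rescaled space $\varepsilon X_j$ by attaching a cone of radius $\rho$ over each cylinder. Between points of $X_j$, its metric $\dot d$ is the infimum of the costs of finite chains in $X_j$. A link $(x,x')$ costs either $\varepsilon d(x,x')$ or, if $x,x'\in Y$, the amount $\mu(\varepsilon d_Y(x,x'))$, where $d_Y\ge d$ is the path metric of $Y$. The function $\mu$ is concave and nondecreasing, equals $2\rho$ on $[\pi\sinh\rho,\infty)$, and satisfies*
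$$\mu(t)\le t\le\pi\sinh(\mu(t)/2)\qquad(0\le t\le\pi\sinh\rho).$$

**(e)** *$\dot d(gx,x)\ge\rho/5$ for $x\in X_j$ and $1\ne g\in K_j$.*

This is the construction of [C, Theorem 6.11 and §7.1], also used in [CS]. For (e), and for the freedom to enlarge $\rho$ with $\delta$ fixed, see also [CSW, Theorem 4.12 and the remark after it]. The rescaling factor tends to zero as $n_0\to\infty$.

The induction in [C] maintains three conditions: elementary subgroups are cyclic, of infinite order or of order dividing $n$; injectivity radii are bounded below; and the axis-overlap invariant $A(G_j,X_j)$ is bounded in terms of $\delta$ alone. These give (c) and, by the local-to-global principle for acylindricity recalled in [CS, §2], give (b).

Put $\Lambda_j=\ker(G_j\to G)$ and $\bar X_j=X_j/\Lambda_j$. The group $G$ acts isometrically on $\bar X_j$, and quotient distances are attained. Write $\zeta$ for the natural maps $X_j\to X_{j+1}$ and $\bar X_j\to\bar X_{j+1}$. They are equivariant and $\varepsilon$-Lipschitz. We record four consequences.

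**(F1)** If $x,y\in X_j$ and $\dot d(x,y)\le\rho/10$, then $d(\zeta x,\zeta y)=\dot d(x,y)$. This follows from (e).

**(F2)** If $p,q\in\bar X_j$ and $d(\zeta p,\zeta q)\le t<2\rho$, then $d(p,q)\le\varepsilon^{-1}\pi\sinh(t/2)$. Indeed, subadditivity of $\mu$ gives $\dot d\ge\mu(\varepsilon d)$.

**(F3)** Every $1\ne g\in\Lambda_j$ moves every point of $X_j$ by at least $\rho/5$. Apply (e) at the last level where the image of $g$ is nontrivial.

**(F4)** Each component of $\bar X_{j+1}\setminus\zeta(\bar X_j)$ has stabilizer of order at most $n$ in $G$. It is the image of an open cone, so its stabilizer is cyclic.

## 3. Finite configurations have leaves

Fix a universal $s_0\ge\kappa$, large compared with all the $O(1)$ terms below.

Call $V\subset X_j$ *$\Lambda_j$-finite* if it is a nonempty union of finitely many $\Lambda_j$-orbits. A point $v\in V$ is *$(s,R)$-branching* if there are $v_1,\dots,v_4\in V$ with
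$$10s\le d(v,v_i)\le R,\qquad (v_i,v_k)_v\le s\quad(i\ne k).$$

**Proposition 3.1.** *Let $H\ge1$, let $\rho$ be sufficiently large in terms of $H$, and put $R=H/\varepsilon$. For all $j$ and all $s\ge s_0$, every $\Lambda_j$-finite set has a point that is not $(s,R)$-branching.*

A related argument with aperiodic walks and deletion of low-degree vertices is used for words in [CST]. We need a version valid at every scale.

*Proof.* Suppose every point of $V$ is $(s,R)$-branching. In particular, $10s\le R$. We claim that every point of $\zeta V$ is $(s',R')$-branching, where $s'\ge s_0$ and $R'$ depend only on $H$.

*Walks that avoid cylinders.* At each $v$, fix four geodesics $[v,v_i]$ as above and call them *steps*. Let $c_0=O(1)$ be a thinness constant for quadrilaterals. A step *follows* $Y$ if, after deleting length $3s$ at each end, it lies within $c_0$ of $\ell_Y$. A step whose ends are within $2s$ of $\ell_Y$ follows $Y$. By (c), a step follows at most one cylinder.

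At most two steps at $v$ follow a given $Y$. Otherwise, their points at distance $3s$ from $v$ would give three points within $c_0$ of a line, with all pairwise distances in $[4s,6s]$. This is impossible. Also, for any $w$, hyperbolicity shows that at most one $v_i$ satisfies $(w,v_i)_v>s+\delta$.

Each step at $v$ therefore extends to an infinite walk $v=w_0,w_1,\dots$ such that $(w_{t-1},w_{t+1})_{w_t}\le s+\delta$ and no two consecutive steps follow the same cylinder.

Join any two of these four walks into a sequence $(x_t)_{t\in\mathbb Z}$. The standard lemma on broken geodesics (see [CS, §2.2]) gives
$$(x_a,x_b)_{x_t}\le s+3\delta\qquad(a\le t\le b).$$
Thus $d(x_a,x_t)$ increases by at least $7s$ at each step, and each such $x_t$ lies within $3s/2$ of $\gamma=[x_a,x_b]$. The nearest points on $\gamma$ occur in order, with gaps at most $2R$.

No subsegment of $\gamma$ of length $10R$ lies within $s/2$ of a line $\ell_Y$. If one did, three consecutive steps would follow $Y$, and two of them would be consecutive in the same walk.

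*These walks are undistorted.* The function $h(w)=(w,x_b)_{x_a}$ is 1-Lipschitz and is arclength on $\gamma$. Its oscillation on any $Y$ is at most $11R$. Otherwise, by tree approximation, a geodesic joining two points of $Y$ would run within $O(1)$ of a subsegment of $\gamma$ of length $10R$.

Since $\mu(t)\ge\frac12\min(t,1)$, the change in $\varepsilon h$ across any link is at most $22H$ times its cost. Hence
$$\dot d(x,y)\le\varepsilon d(x,y)\le22H\,\dot d(x,y)\qquad(x,y\in\gamma).\tag{3.1}$$

*Passing to the next level.* Choose $s'\ge s_0$ larger than $H$ plus the Morse constant for $(22H,0)$-quasigeodesics in a $\delta$-hyperbolic space. Put $R'=10s'+H$, and require $\rho\ge440HR'$.

By (3.1), the $i$th walk has a first vertex $u_i$ with $\dot d(v,u_i)\ge10s'$. Then $\dot d(v,u_i)\le R'$, so (F1) gives $10s'\le d(\zeta v,\zeta u_i)\le R'$.

For $i\ne k$, the geodesic $\gamma=[u_i,u_k]$ has rescaled length at most $44HR'\le\rho/10$. By (3.1) and (F1), $\zeta\gamma$ is a $(22H,0)$-quasigeodesic. It passes within $H$ of $\zeta v$. Thus $(\zeta u_i,\zeta u_k)_{\zeta v}\le s'$, proving the claim.

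Since $R'\le\rho\le R$, we can iterate the claim. At a sufficiently high level, the image of $V$ has a set of orbit representatives of diameter at most 1. By (F3), any two of its points are then at distance at most 1 or at least $\rho/5-1>R'$. This contradicts branching. ∎

We now fix the universal constants
$$r=302s_0,\qquad H=2\pi\sinh(150r),$$
then $\rho$ as in Proposition 3.1, and finally an odd $n\ge n_0(\Gamma,\rho)$. Put $R=H/\varepsilon$. By (F2), for $p,q\in\bar X_j$,
$$d(\zeta p,\zeta q)\le300r\Rightarrow d(p,q)\le R/2,\qquad d(\zeta p,\zeta q)\le6r\Rightarrow d(p,q)\le R/4.\tag{3.2}$$

**Lemma 3.2.** *Let $t\ge s_0$. Any finite family of geodesic segments in $X_j$ with lengths in $[300t,R/2]$ can be oriented so that the following holds. Let $u_e$ be the tail of $e$, and let $y_e\in e$ be at distance $10t$ from $u_e$. For each $x\in X_j$, the set*
$$\{gy_e:\ g\in\Lambda_j,\ d(gu_e,x)\le t\}$$
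*is covered by 50 balls of radius $t$.*

*Proof.* Apply Proposition 3.1, with $s=20t$, to the $\Lambda_j$-orbits of all endpoints. Some segment has a non-branching endpoint. Make this its tail, remove the segment, and repeat.

Given $x$, consider the translates $ge$ with $d(gu_e,x)\le t$. Choose one whose segment $e$ was removed earliest, and let $v$ be its tail. At that stage, $v$ was non-branching and the heads of all these translates were present. Their distances from $v$ lie in $[298t,R]$.

A maximal set of these heads $w_i$ with pairwise Gromov products at most $20t$ at $v$ therefore has at most three elements. Every head $w$ satisfies $(w,w_i)_v>20t$ for some $i$. The corresponding tail is within $2t$ of $v$. By thinness of triangles, the corresponding point $gy_e$ is within $O(1)$ of the initial part of $[v,w_i]$ of length $13t$. Fourteen balls of radius $t$ suffice for each $i$. ∎

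Put $D_1=50\nu(2r)$. For $p\in\bar X_j$, call $U\subset G$ *$p$-sparse* if every ball of radius $r$ contains $gp$ for at most $D_1$ elements $g\in U$.

**Lemma 3.3.** *If $p,p'\in\bar X_j$ and $d(p,p')\ge300r$, then every finite $Z\subset G$ is the union of a $p$-sparse set and a $p'$-sparse set.*

*Proof.* A $\zeta p$-sparse set is $p$-sparse. We may therefore pass to the last level at which the two points are at distance at least $300r$. There $d(p,p')\le R/2$, by (3.2).

Choose a geodesic $[\tilde p,\tilde p']$ in $X_j$ realizing this distance, and a lift $\tilde g\in G_j$ of each $g\in Z$. Orient the segments $\tilde g[\tilde p,\tilde p']$ by Lemma 3.2 with $t=r$. Let $U$ consist of those $g$ whose tail is $\tilde g\tilde p$.

Consider the $g\in U$ with $gp$ in a given $r$-ball, and lift its centre to $x\in X_j$. After changing the lifts by elements of $\Lambda_j$, we have $d(\tilde g\tilde p,x)\le r$. Let $y\in[\tilde p,\tilde p']$ be at distance $10r$ from $\tilde p$. The points $\tilde gy$ lie in 50 balls of radius $r$.

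If $\tilde gy$ and $\tilde g'y$ lie in the same ball, then $\tilde g^{-1}\tilde g'$ moves both $\tilde p$ and $y$ by at most $2r$. Since $10r\ge\kappa+8r$, (b) allows at most $\nu(2r)$ elements per ball. So $U$ is $p$-sparse. Symmetrically, $Z\setminus U$ is $p'$-sparse. ∎

**Lemma 3.4.** *There is $D_2$, independent of $j$, with the following property. In any finite family of geodesic segments of length at most $R/2$ in $X_j$, each segment can be cut into two pieces, one attached to each end, as follows. For every $x\in\bar X_j$, the pieces attached to ends that project within $s_0$ of $x$ have images covered by $D_2$ balls of radius $301s_0$.*

*Proof.* We obtain a bound $D(L)$ for lengths at most $L\le R/2$ by induction. Cut segments shorter than $300s_0$ anywhere. In particular, $D(L)=1$ works for $L<300s_0$.

Orient the other segments by Lemma 3.2 with $t=s_0$, and remove length $10s_0$ at each tail. Cut the shortened segments by induction, then restore each removed part to the adjacent piece.

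The short segments and removed parts relevant to $x$ project into the ball of radius $301s_0$ about $x$. The relevant ends of the shortened segments project into 51 balls of radius $s_0$: fifty for tails and one for heads. Hence $D(L)\le1+51D(L-10s_0)$. ∎

## 4. Centres of triangles

A *triangle* is a triple $t=(g_1,g_2,g_3)\in G^3$ with $g_1g_2g_3=1$. Indices are taken modulo 3. A *centre* of $t$ in a $G$-set is a triple $(p_1,p_2,p_3)$ with $p_i=g_ip_{i+1}$. Any choice of $p_1$ determines a centre.

For a finite set $\mathcal T$ of triangles, let $\|\mathcal T\|$ be the least constant such that
$$\sum_{t\in\mathcal T}f_1(g_1)f_2(g_2)f_3(g_3)\le\|\mathcal T\|\,\|f_1\|_2\|f_2\|_2\|f_3\|_2$$
for all $f_i\ge0$. The next lemma is the classical centroid argument going back to Haagerup; see [S].

**Lemma 4.1.** *Suppose the triangles of $\mathcal T$ have centres in a $G$-set with stabilizers of order at most $n$. Suppose that each set $L_i(g)=\{p_i(t):g_i(t)=g\}$ has at most $M$ elements. Then $\|\mathcal T\|\le(nM)^{3/2}$.*

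*Proof.* Let $F_i(p,q)$ be the sum of $f_i(g)$ over all $g$ with $gq=p\in L_i(g)$. There are at most $n$ terms, so $\|F_i\|_{HS}^2\le nM\|f_i\|_2^2$. The sum to be estimated is at most $\operatorname{tr}(F_1F_2F_3)\le\prod_i\|F_i\|_{HS}$. ∎

A *$(j,M)$-centring* of $\mathcal T$ assigns to each triangle a centre in $\bar X_j$ so that every set $\{p_i(t):g_i(t)=g\}$ is covered by at most $M$ balls of radius $r$.

**Lemma 4.2.** *If $\mathcal T$ has a $(j+1,M)$-centring, then $\mathcal T=\mathcal T'\sqcup\mathcal T''$, where $\mathcal T'$ has a $(j,2D_2M)$-centring and $\|\mathcal T''\|\le(nM)^{3/2}$.*

*Proof.* Let $\mathcal T''$ consist of the triangles for which the $2r$-ball about $p_1(t)$ misses $\zeta(\bar X_j)$. Replace each $p_i(t)$ by its component in $\bar X_{j+1}\setminus\zeta(\bar X_j)$. Such points in a common $r$-ball have the same component. Thus (F4) and Lemma 4.1 bound $\|\mathcal T''\|$.

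For each remaining triangle, choose a centre $(p_i'(t))$ in $\bar X_j$ with $d(\zeta p_i'(t),p_i(t))\le2r$. If $p_i(t)$ and $p_i(t')$ lie in a common $r$-ball, then $d(p_i'(t),p_i'(t'))\le R/4$ by (3.2). So there are lists $L_i(g)\subset\bar X_j$ of at most $M$ points such that $p_i'(t)$ is within $R/4$ of some $u_i\in L_i(g_i)$.

For each $t$, choose lifts with $\tilde g_1\tilde g_2\tilde g_3=1$ in $G_j$. Put $h_1=1$ and $h_{i+1}=h_i\tilde g_i$. Lift $p_1'(t)$ to $\tilde p$. Choose $v_i$ within $R/4$ of $\tilde p$ so that $h_i^{-1}v_i$ projects to $u_i$. Then $h_{i+1}^{-1}v_i$ projects to $g_i^{-1}u_i$.

Apply Lemma 3.4 to the family of all segments $h_i^{-1}[v_{i-1},v_i]$, for all $t$ and $i$. Let $w_i\in[v_{i-1},v_i]$ correspond to the cut point. For $x\in\bar X_j$, let $S(x)$ be the union of the images of the pieces attached to ends over $x$.

Put $P_i=[w_i,v_i]\cup[v_i,w_{i+1}]$. The image of $h_i^{-1}P_i$ lies in
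$$\bigcup_{u\in L_i(g_i)}\bigl(S(u)\cup g_iS(g_i^{-1}u)\bigr).$$
This set depends only on $i$ and $g_i$, and is covered by $2D_2M$ balls of radius $301s_0$.

By hyperbolicity, some point $o$ is within $O(1)$ of all three geodesics $[w_i,w_{i+1}]$. It is therefore within $s_0$ of each $P_i$. The images of the points $h_i^{-1}o$ give the required centring. ∎

**Corollary 4.3.** *There is $D=D(G)$ such that $\|\mathcal T\|\le D^{j+1}M^{3/2}$ whenever $\mathcal T$ has a $(j,M)$-centring.*

*Proof.* Apply Lemma 4.2 $j$ times. The space $\bar X_0$ is a locally finite Cayley graph of $G$. Move each remaining $p_1(t)$ to a nearest vertex, adjust $p_2,p_3$ accordingly, and apply Lemma 4.1. ∎

**Proof of Theorem A(2).** Let $\mathcal T$ be a finite set of triangles with $|g_1|\le L$. Let $o_j\in\bar X_j$ be the image of the identity vertex. For some $j\le C_G\log(2+L)$ we have $d(g_1o_j,o_j)\le r$ for all these triangles. The centres $(o_j,g_1^{-1}o_j,g_3o_j)$ form a $(j,1)$-centring. Corollary 4.3 bounds $\|\mathcal T\|$ polynomially in $L$, which is property RD. ∎

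## 5. Counting triangles

Let $T(A,B,C)$ be the number of triangles in $A\times B\times C$.

**Theorem 5.1.** *For every $\theta\in(1/2,1)$ there is $K_\theta$ such that, for all finite $A,B,C\subset G$,*
$$T(A,B,C)\le K_\theta|A|^\theta|B|^{1/2}|C|^{1/2}.$$

Lemma 4.2 loses a constant factor at each level. We show that, for an extremal triple, this loss can be repaired after boundedly many levels.

### 5.1. Extremal triples

Pass to nonempty subsets of $A,B,C$ maximizing $T/(|A|^\theta|B|^{1/2}|C|^{1/2})$. Put $N=|A|$ and $\sigma=2\theta-1$. Since $T\le N\min(|B|,|C|)$, the ratio is at most $N$. It suffices to bound $N$ when the ratio is at least 1. In that case,
$$T^2\ge N^{1+\sigma}|B||C|,\qquad T\ge N^\sigma\max(|B|,|C|).\tag{5.1}$$
In this section, $\lesssim$ hides constants depending only on $G$ and $\theta$. The notation $o(1)$ refers to $N\to\infty$, uniformly in the level $j$.

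Let $P$ be the uniform probability measure on the triangles $(a,b,c)$. We also write $P$ for its marginals; for example, $P(A',C')=P(a\in A',c\in C')$. Maximality gives
$$P(A',B',C')\le\Bigl(\frac{|A'|}{|A|}\Bigr)^\theta\Bigl(\frac{|B'|}{|B|}\Bigr)^{1/2}\Bigl(\frac{|C'|}{|C|}\Bigr)^{1/2}.$$
Deleting a single element shows that
$$P(a)\ge\frac1{2N},\qquad P(b)\ge\frac1{2|B|},\qquad P(c)\ge\frac1{2|C|}.\tag{5.2}$$
Consequently,
$$P(A',C')\le4P(A')^\theta P(C')^{1/2},\tag{5.3}$$
and the same holds with $B'$ in place of $C'$.

**Lemma 5.2.** *Let $0<\xi<1$ and $k\ge1$. Let $t\mapsto z_t$ map some of the triangles into a metric space. Suppose that for each fixed $a$, and for each fixed $c$, the corresponding points $z_t$ are covered by $M$ sets of diameter at most $\Delta$. After discarding triangles of measure at most $\xi$, the remaining points are covered by*
$$C_{\theta,\xi}\,M^{4/\sigma}N^{(1+\sigma)^{-k}}$$
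*balls of radius $(4k+1)\Delta$. The same holds with $b$ in place of $c$.*

*Proof.* Form a bipartite graph on $A\times\{1,\dots,M\}$ and $C\times\{1,\dots,M\}$. Each triangle gives one edge, whose ends record covering sets containing $z_t$. Adjacent edges have their points at distance at most $\Delta$.

Put $\beta=\xi/(2M)$. Repeatedly delete any vertex $(a,i)$ whose remaining edges have measure less than $\beta P(a)$, and likewise for vertices $(c,i)$. The total measure deleted is at most $\xi$.

Fix a remaining vertex $v$ on the $A$ side. Let $A_h\subset A$ consist of the elements represented within distance $2h$ of $v$. Let $C_h\subset C$ consist of those represented within distance $2h+1$. The degree condition and (5.3) give
$$\beta P(A_h)\le P(C_h),\qquad \beta P(C_h)\le4P(A_{h+1})^\theta P(C_h)^{1/2}.$$
Thus $P(A_{h+1})^{1+\sigma}\ge\beta^3P(A_h)/16$. By (5.2),
$$P(A_k)\ge(\beta^3/16)^{1/\sigma}(2N)^{-(1+\sigma)^{-k}}.$$

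Take a maximal disjoint family of graph balls of radius $2k$ centred on the $A$ side. Each $a$ is represented in at most $M$ of them. Since $1+3/\sigma\le4/\sigma$, their number satisfies the stated bound. Every remaining vertex on the $A$ side is within $4k$ of one of their centres, which gives the stated radius. ∎

### 5.2. Blocks

For $p,q\in\bar X_j$, put
$$Q(p,q;t)=\{a\in A:d(aq,p)\le t\}.$$
A *$j$-block* is a set $Q(p,q;r)$. Write $\operatorname{Cov}(j,M,\xi)$ if at most $M$ such blocks cover $A$ outside a set of $P$-measure at most $\xi$.

Put $\tau=\sigma^2/100$. Choose $\eta\in(0,1/4)$ and positive integers $k,J$ with
$$32\eta^{\theta+1/2}\le\eta/4,\qquad(1+\sigma)^{-k}\le\tau/3,\qquad601(4k+1)\varepsilon^J\le1.$$
Applying $\zeta^J$ gives:

$(*)$ *At level $j$, any $Q(p,q;t)$ with $t\le601(4k+1)r$ is contained in a $(j+J)$-block.*

We also need a counting observation. Suppose $A_l\subset Q(p_l,q_l;r)$, for $1\le l\le M$, are disjoint. Call $l$ *popular at $c$* if
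$$P(A_l,c)\ge\frac{\eta}{20M}P(c),$$
and define popularity at $b$ in the same way. A triangle with $a\in A_l$ satisfies $d(b^{-1}q_l,cp_l)\le r$. If $U\subset C$ is $p_l$-sparse, there are therefore at most $D_1|B|$ triangles with $a\in A_l$ and $c\in U$. If $l$ is also popular at every point of $U$, then (5.1) and (5.2) give
$$P(U)\lesssim MN^{-\sigma},\qquad |U|\lesssim\frac{M|B||C|}{T}.\tag{5.4}$$
The same bounds hold for $U\subset B$ if $U^{-1}$ is $q_l$-sparse and $l$ is popular at every point of $U$.

### 5.3. Proof of Theorem 5.1

Assume that $N$ is sufficiently large. We prove three implications.

**Step 1: descend.** *$\operatorname{Cov}(j,N^\tau,\eta)$ implies $j\ge3J+1$ and $\operatorname{Cov}(j-2J-1,N^{\sigma/10},2\eta)$.*

Assign each covered $a$ to one block $Q(p_l,q_l;r)$. The centres $(p_l,a^{-1}p_l,cp_l)$ give a $(j,N^\tau)$-centring of triangles of measure at least $1-\eta$.

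By (5.1), any set $\mathcal T$ of our triangles satisfies
$$P(\mathcal T)\le\|\mathcal T\|N^{-\sigma/2}.$$
If $j\le3J$, Corollary 4.3 would give $1-\eta\lesssim N^{3\tau/2-\sigma/2}=o(1)$. So $j\ge3J+1$.

Apply Lemma 4.2 $3J+1$ times. This discards measure $o(1)$ and leaves a $(j-3J-1,M)$-centring with $M\lesssim N^\tau$. The points $p_1(t)=c^{-1}p_3(t)$ satisfy the hypothesis of Lemma 5.2 for $a,c$. The points $p_2(t)=a^{-1}p_1(t)$ satisfy it for $a,b$. Apply that lemma to both, with $\Delta=2r$ and $\xi=\eta/3$.

The number of pairs of resulting balls is $\lesssim N^{8\tau/\sigma+2\tau/3}$, hence at most $N^{\sigma/10}$. Since $ap_2(t)=p_1(t)$, each remaining $a$ lies in $Q(p,q;4(4k+1)r)$ for the centres $p,q$ of one such pair. The total uncovered measure is at most $2\eta$. Now use $(*)$.

**Step 2: recover the lost measure.** *$\operatorname{Cov}(j,N^{\sigma/10},2\eta)$ implies $\operatorname{Cov}(j+J,N^{\sigma/5},\eta/2)$.*

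Partition the covered set $A^*$ into sets $A_l\subset Q(p_l,q_l;r)$, with $1\le l\le M\le N^{\sigma/10}$.

Let $C_0$ be the set of $c$ with no popular index. At least half the triangles at each such $c$ have $a\notin A^*$, so $P(C_0)\le4\eta$. Define $B_0$ similarly. By (5.3), the triangles with $a\notin A^*$ and with $b\in B_0$ or $c\in C_0$ have measure at most
$$8(2\eta)^\theta(4\eta)^{1/2}\le\eta/4.$$
Discard them.

Now fix $a,l,m$ with $d(aq_m,p_l)\ge300r$. Consider the triangles with this $a$ for which $l$ is popular at $c$ and $m$ is popular at $b$. By Lemma 3.3, their elements $c$ split into a $p_l$-sparse set and an $aq_m$-sparse set. For the second set, the corresponding elements $b^{-1}=ca$ form a $q_m$-sparse set. So (5.4) bounds the number of these triangles by a constant times $M|B||C|/T$.

Summing over $a,l,m$, their total measure is
$$\lesssim\frac{NM^3|B||C|}{T^2}\le M^3N^{-\sigma}=o(1).$$
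Discard them too. Every remaining triangle has $a\in Q(p_l,q_m;300r)$ for some $l,m$. There are at most $N^{\sigma/5}$ such sets, and $(*)$ applies.

**Step 3: reduce the number of blocks.** *$\operatorname{Cov}(j,N^{\sigma/5},\eta/2)$ implies $\operatorname{Cov}(j+J,N^\tau,\eta)$.*

Again partition the covered set into sets $A_l\subset Q(p_l,q_l;r)$, now with $M\le N^{\sigma/5}$. Keep only triangles with $a\in A_l$ for an index $l$ popular at both $b$ and $c$. This discards measure at most $\eta/2+\eta/10$.

If $d(p_l,p_m)\ge300r$, then Lemma 3.3 and (5.4) show that the set of $c$ at which both $l$ and $m$ are popular has measure $\lesssim MN^{-\sigma}$. Discard these $c$ for all such pairs. Do the same for $b$, using $q_l,q_m$. The additional loss is $\lesssim M^3N^{-\sigma}=o(1)$.

Assign to each remaining triangle the points $p_l,q_l$ of its block. Both are determined by $a$. For fixed $c$, the points $p_l$ have diameter at most $300r$. For fixed $b$, so do the points $q_l$.

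Apply Lemma 5.2 twice, with multiplicity 1, $\Delta=300r$ and $\xi=\eta/10$. The total loss is less than $\eta$. The remaining $a$ are covered by $\lesssim N^{2\tau/3}$ sets of the form $Q(p,q;601(4k+1)r)$. Now use $(*)$.

**Conclusion.** Together, the three steps show that $\operatorname{Cov}(j,N^\tau,\eta)$ implies both $j\ge3J+1$ and $\operatorname{Cov}(j-1,N^\tau,\eta)$. But the finite set $A$ lies in a single $j$-block for large $j$, because $\zeta$ contracts distances. This gives an infinite descent, a contradiction. Hence $N$ is bounded in terms of $G$ and $\theta$. ∎

## 6. Consequences

**Proof of Theorem A(3).** Take $C=(AB)^{-1}$ in Theorem 5.1. Then $T=|A||B|$, so $|AB|\ge K_\theta^{-2}|A|^{2-2\theta}|B|$. ∎

**Proof of Theorem A(1).** Let $|A|=N$, and let $\xi,\xi'\ge0$ be finitely supported unit vectors in $\ell^2(G)$. Put
$$B_i=\{b:2^i\le\xi(b)<2^{i+1}\},\qquad C_l=\{c:2^l\le\xi'(c^{-1})<2^{l+1}\}.$$
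Then $\sum_i4^i|B_i|\le1$, $\sum_l4^l|C_l|\le1$, and
$$\langle\lambda(1_A)\xi,\xi'\rangle\le4\sum_{i,l}2^{i+l}T(A,B_i,C_l).$$

Let $h=\lceil\log_2N\rceil$. By Theorem 5.1 and Cauchy–Schwarz, the terms with $|i-l|\le h$ contribute at most $(2h+1)K_\theta N^\theta$ to the sum. The bound $T\le N|B_i|$ shows that the terms with $l<i-h$ contribute at most 1. The terms with $i<l-h$ are symmetric. Since $\theta>1/2$ is arbitrary, we can absorb the logarithm and obtain
$$\|\lambda(1_A)\|\le C_\theta|A|^\theta\qquad(1/2<\theta<1).$$

For $\varphi\in B_\lambda(G)$, choose $f$ with $|f|=1_A$ and $f\varphi=|\varphi|1_A$. Since $\|\lambda(f)\|\le\|\lambda(1_A)\|$,
$$\sum_{a\in A}|\varphi(a)|\le C_\theta|A|^\theta\|\varphi\|.$$
The $N$th largest value of $|\varphi|$ is therefore at most $C_\theta N^{\theta-1}\|\varphi\|$. Given $p>2$, choose $\theta$ with $p(1-\theta)>1$. This gives
$$\|\varphi\|_p\le C_p\|\varphi\|_{B_\lambda(G)}.\tag{6.1}$$
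Hölder's inequality, applied to coefficients of $\lambda$, yields $\|\lambda(f)\|\le C_p\|f\|_{p/(p-1)}$. ∎

**Proof of Theorem B.** By (6.1) with $p=4$,
$$B_\lambda(G)B_\lambda(G)\subset\ell^2(G)\subset A(G).$$
A character of $B_\lambda(G)$ therefore cannot vanish on the ideal $A(G)$. Since $A(G)$ has spectrum $G$, the character is evaluation at a point.

For Arens regularity we split into a finite part and a tail (compare [LS, §3.4]). Let $x\in VN(G)$ and put $\hat x=x\delta_e\in\ell^2(G)$. For $u,v\in A(G)$ we have $uv\in\ell^2(G)$, so
$$\langle x,uv\rangle=\sum_g\hat x(g)u(g)v(g).$$
For finite $F\subset G$, (6.1) gives
$$\sum_{g\notin F}|\hat x(g)u(g)v(g)|\le C_4^2\,\|\hat x1_{G\setminus F}\|_2\,\|u\|\,\|v\|.\tag{6.2}$$

Let bounded nets $u_\alpha,v_\beta$ converge weak\* to $\Phi,\Psi\in A(G)^{**}$. They converge pointwise to the functions $\varphi,\psi\in B_\lambda(G)$ obtained by restricting $\Phi,\Psi$ to $C^*_\lambda(G)$. By (6.2), both iterated limits of $\langle x,u_\alpha v_\beta\rangle$ equal $\sum_g\hat x(g)\varphi(g)\psi(g)$. Thus both Arens products of $\Phi$ and $\Psi$ equal $\varphi\psi\in A(G)$, and $A(G)$ is Arens regular.

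Finally, we use a triangular representation in the spirit of Varopoulos's criterion for operator algebras. Let $f$ be finitely supported with $\|\lambda(f)\|\le1$. Choose a pointwise square root $w$ of $f$, so that $\|w\|_4\le1$. For $u\in B_\lambda(G)$, define an operator on $\mathbb C\oplus\ell^2(G)\oplus\mathbb C$ by
$$\pi_f(u)=\begin{pmatrix}0&(wu)^{\mathsf T}&\sum_g f(g)u(g)\\0&M_u&wu\\0&0&0\end{pmatrix},$$
where $M_u$ is multiplication by $u$. Direct multiplication shows that $\pi_f$ is a homomorphism. By (6.1),
$$\Bigl|\sum_gf(g)u(g)\Bigr|\le\|\pi_f(u)\|\le(2+2C_4)\|u\|.$$
Hence $\bigoplus_f\pi_f$ is bounded above and below on $B_\lambda(G)$, and also on its closed subalgebra $A(G)$. ∎
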